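# Weighted ergodic theorems for amenable groups

Claude

*Autonomous unpublished manuscript*

## Introduction

The Wiener–Wintner theorem [WW41] allows ergodic averages to be weighted by characters, with a null set that does not depend on the character. It has been extended in two directions. The first enlarges the class of structured weights, to polynomial phases [Les93] and to nilsequences [HK09, EZ13]. The second admits random weights, as in Bourgain's return times theorem [BFKO89] and its multiple term version due to Rudolph [Rud98]. The return times theorem was carried over to amenable groups by Ornstein and Weiss [OW92] and by Zorin-Kranich [ZK13]. Over $\mathbb Z$ the two directions were joined in [ALR95] and [ZK13].

The results on nilsequences rest on Host–Kra structure theory. The results on amenable groups rest on covering lemmas, which need special Følner sequences. All of them give sufficient conditions, and leave open which weights are good and along which Følner sequences.

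We answer both questions for bounded weights. Fix a Følner net along which the unweighted pointwise ergodic theorem holds for bounded functions. Our main result, Theorem 2.1, says that a family of weights is good for every system, with one null set for the whole family, **if and only if** it is good for its own Furstenberg systems. The proof uses neither structure theory nor a covering lemma.

One consequence is that the return times theorem holds along a Følner net exactly when the pointwise ergodic theorem does. For abelian groups the same is true of the multiple term theorem. This covers, for instance, unrestricted rectangles in $\mathbb Z^d$. Another consequence is a joint extension of the Wiener–Wintner theorem and Walsh's nilpotent ergodic theorem, valid for every countable amenable group.

Testing a weight against its own translates is the idea of the Bourgain–Furstenberg–Katznelson–Ornstein orthogonality criterion [BFKO89]; see also [LMM94], [ZK13, §5.1] and [Tal25]. Joinings were introduced into the subject by Rudolph [Rud94] and used further by Lesigne, Rittaud and de la Rue [LRR03]. Our decomposition into dual functions and a uniform remainder is of the kind used by Gowers [Gow10] and Walsh [Wal12]. The iterated squares in Section 4 follow [Rud98] and [ZK13, §5.2].

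The method has limits. It does not treat sparse sequences, and we prove the multiple term theorem only for abelian groups. We do not settle the two central open problems around [ZK13]: pointwise convergence of nilpotent multiple averages, and IP polynomial recurrence without finite generation.

### Summary

In Section 1 we fix the setting.

In Section 2 we characterize good families of weights. We show that the orthogonality condition of [ZK13] is not necessary, and we strengthen the universality theorem of [LRR03].

In Section 3 we prove that almost every orbit is a good weight for all nilpotent polynomial multiple averages over a countable amenable group.

In Section 4 we prove Wiener–Wintner return times theorems and identify the points at which they hold.

## 1. Background from ergodic theory

Throughout, $\mathcal G$ is a locally compact second countable amenable group with left Haar measure $|\cdot|$.

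A *space* is a nonempty compact metric space with a continuous left $\mathcal G$-action. A *system* is a space with an invariant Borel probability measure. Every measurable measure-preserving action on a standard probability space is isomorphic to a system [Var63]. Bounded functions are always Borel. Products of spaces carry the diagonal action.

### 1.1 Følner nets

**Definition 1.1.** A *Følner net* is a countable family $(\Phi_\alpha)_{\alpha\in A}$ of compact sets of positive measure, together with an unbounded function $\ell\colon A\to\mathbb N$, such that
$$\lim_\alpha |a\Phi_\alpha\triangle\Phi_\alpha|/|\Phi_\alpha|=0\qquad\text{for every }a\in\mathcal G.$$
Limits in $\alpha$ are taken as $\ell(\alpha)\to\infty$. We write $\mathbb E_\alpha$ for the average over $h\in\Phi_\alpha$.

Convergence along such a net can be tested on sequences $(\alpha_n)$ with $\ell(\alpha_n)\to\infty$. Hence the dominated convergence theorem applies.

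**Definition 1.2.** A Følner net is *good* if, for every system $(Y,\nu)$ and every bounded function $g$, the averages $\mathbb E_\alpha\, g(hy)$ converge for $\nu$-a.e. $y$.

If $\nu$ is ergodic, then the limit is $\int g\,d\nu$ by the mean ergodic theorem. The following nets are good:

- tempered Følner sequences [Lin01];
- the rectangles $\prod_i[1,N_i]\subset\mathbb Z^d$, with $\ell=\min_i N_i$ [Dun51, Zyg51];
- intervals in $\mathbb Z$ of growing length that satisfy the cone condition [BJR90].

*From now on we fix a good Følner net, except in Corollary 4.2.*

### 1.2 Generic points

For a point $x$ of a space $X$, let $V(x)$ be the set of weak\* cluster points of the measures $\mathbb E_\alpha\delta_{hx}$. By the Følner property its members are invariant. The resulting systems are the *Furstenberg systems* of $x$.

The point $x$ is *generic* if $V(x)$ has a single member, which we denote by $\mathrm m_x$. The generic points form a Borel set, and $x\mapsto \mathrm m_x$ is Borel.

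In a system $(X,\mu)$ almost every point is generic, and $\int \mathrm m_x\,d\mu(x)=\mu$. If $\mu$ is ergodic, then $\mathrm m_x=\mu$ almost everywhere.

**Lemma 1.3.** *Let $f$ be a bounded function on a system $(X,\mu)$. Then there are $f_n\in C(X)$ with $\|f_n\|_\infty\le\|f\|_\infty$ such that*
$$\lim_{n}\lim_\alpha\mathbb E_\alpha|f-f_n|(hx)=0\quad\text{for a.e. }x.$$

*Proof.* Choose $f_n$ with $\sum_n\|f-f_n\|_1<\infty$. The inner limit exists almost everywhere and has integral $\|f-f_n\|_1$. ∎

### 1.3 Null sets

Our exceptional sets involve uncountably many weights, so they need not be Borel. They will be analytic or coanalytic, hence universally measurable [Kec95, §29].

We also use the Kondô–Tugué theorem [Kec95, Theorem 29.26]: if $E\subset X\times Z$ is analytic, then the set of pairs $(x,\theta)$, where $\theta$ is a probability measure on $Z$ with $\theta(E_x)>0$, is analytic.

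**Lemma 1.4.** *Let $\theta=\int\theta_t\,dP(t)$ be an integral of Borel probability measures, and let $E$ be universally measurable. Then $\theta(E)=0$ if and only if $\theta_t(E)=0$ for a.e. $t$.*

*In particular, a universally measurable set that is null for every ergodic measure on a space is null for every invariant measure.*

*Proof.* Choose Borel sets $E'\subset E\subset E''$ of equal $\theta$-measure. Use $E''$ for one implication and $E'$ for the other. The last assertion follows by ergodic decomposition. ∎

## 2. Universally good weights

A family of weights is given by a space $X$, a function $f\in C(X)$ and a set $X_0\subset X$. Its members are the functions $h\mapsto f(hx)$ with $x\in X_0$.

**Theorem 2.1.** *Let $X$ be a space, $f\in C(X)$, and $X_0\subset X$ a Borel set. The following statements are equivalent.*

1. *For every system $(Y,\nu)$ and every bounded function $g$ on $Y$ there is a $\nu$-conull set $Y_1$ such that $\mathbb E_\alpha f(hx)g(hy)$ converges for all $x\in X_0$ and $y\in Y_1$.*
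2. *For every $\kappa\in\bigcup_{x\in X_0}V(x)$ there is a $\kappa$-conull set $X_1$ such that $\mathbb E_\alpha f(hx)\overline{f(h\xi)}$ converges for all $x\in X_0$ and $\xi\in X_1$.*

*The equivalence also holds with "converges to zero" in both statements.*

For countable $\mathcal G$ every bounded weight arises in this way. Let $\mathbb D$ be the closed unit disc and put
$$X=\mathbb D^{\mathcal G},\qquad (a\omega)(h)=\omega(ha),\qquad f(\omega)=\omega(1_{\mathcal G}). \tag{2.2}$$
Then $f(h\omega)=\omega(h)$. A weight $c\in\mathbb D^{\mathcal G}$ is called *universally good* if statement (1) holds with $X_0=\{c\}$.

**Corollary 2.3.** *Let $\mathcal G$ be countable. A weight $c\in\mathbb D^{\mathcal G}$ is universally good if and only if, for every $\kappa\in V(c)$, the averages $\mathbb E_\alpha\, c(h)\overline{\omega(h)}$ converge for $\kappa$-a.e. $\omega$.*

### 2.1 Dual functions

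Fix a space $X$, a function $f\in C(X)$ with $\|f\|_\infty\le1$, and a system $(Y,\nu)$. A *joining* of an invariant measure $\kappa$ on $X$ with $\nu$ is an invariant measure $\lambda$ on $X\times Y$ with these marginals. Fix a Borel disintegration $\lambda=\int\lambda_y\otimes\delta_y\,d\nu(y)$, and define the *dual function*
$$D_\lambda(y)=\int\overline{f(\xi)}\,d\lambda_y(\xi).$$
It is bounded by one. For bounded $u$ we have
$$\int f\otimes u\,d\lambda=\langle u,D_\lambda\rangle_{L^2(\nu)}. \tag{2.4}$$

The point of the definition is that, along orbits, a dual function is an average of weights.

**Lemma 2.5.** *For a.e. $y$ we have $D_\lambda(hy)=\int\overline{f(h\xi)}\,d\lambda_y(\xi)$ for a.e. $h$. For such $y$, and for all $x\in X$ and all $\alpha$,*
$$\mathbb E_\alpha f(hx)D_\lambda(hy)=\int\mathbb E_\alpha f(hx)\overline{f(h\xi)}\,d\lambda_y(\xi). \tag{2.6}$$

*Proof.* The measure $\lambda$ is invariant and its disintegration is essentially unique. Hence, for each $h$, we have $\lambda_{hy}=h\lambda_y$ for a.e. $y$. Both assertions now follow from Fubini's theorem. ∎

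### 2.2 The structure theorem

**Structure Theorem 2.7.** *Suppose that $\nu$ is ergodic. Let $K$ be a set of invariant probability measures on $X$, let $g$ be a bounded function on $Y$, and let $\epsilon>0$. Then there is a decomposition*
$$g=\sum_{i=1}^r c_iD_{\lambda^i}+u,$$
*where $c_i\in\mathbb C$ and each $\lambda^i$ is a joining of a member of $K$ with $\nu$, such that the following holds for a.e. $y$.*

*Suppose that $\ell(\alpha_n)\to\infty$, that $x_n\in X$, and that all cluster points of $\mathbb E_{\alpha_n}\delta_{hx_n}$ lie in $K$. Then*
$$\limsup_n\big|\mathbb E_{\alpha_n}f(hx_n)u(hy)\big|\le\epsilon. \tag{2.8}$$

*Proof.* Let $J$ be the set of all joinings of members of $K$ with $\nu$. Let $P$ be the orthogonal projection of $L^2(\nu)$ onto the closed linear span of $\{D_\lambda:\lambda\in J\}$.

Choose a finite linear combination $v$ of these dual functions with $\|Pg-v\|_2\le\epsilon$, and put $u=g-v$. The function $u$ is bounded. By (2.4),
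$$\Big|\int f\otimes u\,d\lambda\Big|=|\langle Pg-v,D_\lambda\rangle|\le\epsilon\qquad\text{for every }\lambda\in J. \tag{2.9}$$

Choose $u_m\in C(Y)$ with $\|u-u_m\|_1\to0$. Almost every $y$ is generic for $\nu$ and satisfies
$$\lim_\alpha\mathbb E_\alpha|u-u_m|(hy)=\|u-u_m\|_1\qquad\text{for every }m.$$
Fix such a point $y$, and sequences $(\alpha_n)$ and $(x_n)$ as in the statement. Pass to a subsequence along which the $\limsup$ in (2.8) is attained and the measures
$$\theta_n=\mathbb E_{\alpha_n}\delta_{(hx_n,hy)}$$
converge, say to $\lambda$.

By the Følner property $\lambda$ is invariant. Its first marginal lies in $K$ and its second marginal is $\nu$. Hence $\lambda\in J$.

Since $f\otimes u_m$ is continuous, $\int f\otimes u_m\,d\theta_n\to\int f\otimes u_m\,d\lambda$. Therefore
$$\limsup_n\Big|\int f\otimes u\,d\theta_n-\int f\otimes u\,d\lambda\Big|\le2\|u-u_m\|_1 .$$
Letting $m\to\infty$ and using (2.9), we obtain (2.8). ∎

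*Proof of Theorem 2.1.* Statement (2) is a special case of (1). Assume (2), and normalize $\|f\|_\infty\le1$.

The set of pairs $(x,y)\in X_0\times Y$ at which the averages in (1) diverge is Borel, so its projection to $Y$ is analytic. By Lemma 1.4 it suffices to show that this projection is null when $\nu$ is ergodic.

Fix $\epsilon>0$ and apply Theorem 2.7 with $K=\bigcup_{x\in X_0}V(x)$.

Consider one of the joinings $\lambda=\lambda^i$. Let $X_1$ be the set that (2) provides for its first marginal; we may take it to be Borel. Then $\lambda_y(X_1)=1$ for a.e. $y$. For such $y$, and for every $x\in X_0$, the integrand in (2.6) converges $\lambda_y$-almost everywhere. By dominated convergence,
$$\mathbb E_\alpha f(hx)D_\lambda(hy)$$
converges for a.e. $y$, simultaneously for all $x\in X_0$.

Next apply (2.8) to constant sequences $x_n=x$. For a.e. $y$ it gives
$$\limsup_\alpha|\mathbb E_\alpha f(hx)u(hy)|\le\epsilon\qquad\text{for all }x\in X_0.$$

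Thus, outside a null set that does not depend on $x$, the cluster points of $\mathbb E_\alpha f(hx)g(hy)$ form a set of diameter at most $2\epsilon$. Letting $\epsilon$ run through a null sequence proves (1).

If the limits in (2) vanish, then so do the limits of (2.6). The same argument then gives convergence to zero. ∎

### 2.3 The orthogonality condition

Let $\mathcal G$ be countable and let the net be a sequence. For $c\in\mathbb D^{\mathcal G}$ put
$$S_{\delta,L,R}=\big\{a:\ |\mathbb E_{h\in\Phi_N}c(h)\overline{c(ha)}|<\delta\ \text{ for all }L\le N\le R\big\}.$$
Condition $(\perp)$ of [ZK13, §5.1], written for complex weights, asks the following. For every $\delta>0$ there is $N_\delta$ such that $S_{\delta,L,R}$ has lower density greater than $1-\delta$ whenever $N_\delta\le L\le R$.

Suppose that $(\perp)$ holds, and let $\kappa\in V(c)$. The closed set
$$\big\{\omega:\ |\mathbb E_{h\in\Phi_N}c(h)\overline{\omega(h)}|\le\delta\ \text{ for all }N_\delta\le N\le R\big\}$$
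then has $\kappa$-measure at least $1-\delta$. Letting $R\to\infty$ and then $\delta\to0$ gives statement (2) with limit zero. So $(\perp)$ is sufficient along every good Følner sequence.

It is not necessary, even for the usual averages on $\mathbb Z$.

**Example 2.10.** Let $\Phi_N=[1,N]$, $N_m=4^{m^2}$ and $e(t)=e^{2\pi it}$. For even $m$ choose $1\le j(m)\le m$ so that every positive integer occurs infinitely often. Put
$$\theta_{2j-1}=2^{-j},\qquad \theta_m=2^{-j(m)}+4^{-m}\quad(m\text{ even}).$$
Let $c(n)=e(\theta_mn)$ for $N_{m-1}<n\le N_m$, and $c(n)=1$ for $n\le1$.

Every $\kappa\in V(c)$ is carried by the sequences $ze(\theta\,\cdot)$ with $|z|=1$ and $\theta\in\{0\}\cup\{2^{-j}:j\ge1\}$. Fix such a $\theta$. For large $m$, the distance from $\theta_m-\theta$ to the integers is at least $4^{-m}$. Summing geometric series gives
$$\sum_{n\le N}c(n)e(-\theta n)=O_\theta(4^m)=o(N)\qquad\text{for }N_{m-1}<N\le N_m.$$
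By Theorem 2.1, $c$ is universally good and all the limits are zero.

Now fix a large $j$ and put $N=N_{2j-1}$. Let $m\to\infty$ through even values with $j(m)=j$. All but $o(N_m)$ of the integers $1\le a\le N_m$ satisfy
$$|\mathbb E_{n\le N}c(n)\overline{c(n+a)}|>1/2.$$
Hence $S_{1/2,N,N}$ has lower density zero, and $(\perp)$ fails.

### 2.4 Weak disjointness

Two systems $X$ and $Y$ are *weakly disjoint* if, for all bounded $f$ and $g$, there are conull sets $X'\subset X$ and $Y'\subset Y$ such that $\mathbb E_\alpha f(hx)g(hy)$ converges on all of $X'\times Y'$.

Lesigne, Rittaud and de la Rue [LRR03] proved that an ergodic $\mathbb Z$-system is weakly disjoint from every system provided that it is self-weakly disjoint of every order. Order two suffices.

**Corollary 2.11.** *A system that is weakly disjoint from itself is weakly disjoint from every system.*

*Proof.* Let $(X,\mu)$ be such a system. By Lemma 1.3 it suffices to consider $f\in C(X)$. Choose conull Borel sets $X'$ and $X''$ such that $\mathbb E_\alpha f(hx)\overline{f(h\xi)}$ converges on $X'\times X''$.

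Let $X_0$ consist of the generic points $x\in X'$ with $\mathrm m_x(X'')=1$. This set is Borel and conull. It satisfies statement (2) of Theorem 2.1 with $X_1=X''$. ∎

## 3. Wiener–Wintner theorem for polynomials in nilpotent groups

In this section $\mathcal G$ is countable. We recall the setting of [ZK13, §1.2 and Chapter 2].

A *filtration* of length at most $d$ is a chain of groups
$$G_0=G_1\ge G_2\ge\dots\ge G_{d+1}=\{1\}$$
with $[G_i,G_j]\subset G_{i+j}$. Polynomial maps are defined recursively along this chain. The only polynomial map into the trivial group is the constant map. A map $g\colon\mathcal G\to G_0$ is *polynomial* if every derivative $h\mapsto g(h)^{-1}g(ahb)$ is polynomial for the shifted chain $(G_{i+1})_i$. The translates $h\mapsto g(ahb)$ of a polynomial map are polynomial.

We use the following extension of Walsh's theorem [Wal12].

**Theorem 3.1** ([ZK13, Chapter 2]). *Let a group with a filtration of finite length act on a probability space $Z$ by measure-preserving transformations. Let $g_1,\dots,g_j$ be polynomial maps from $\mathcal G$ to this group, and let $f_0,\dots,f_j\in L^\infty(Z)$. Then the averages of*
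$$f_0\cdot g_1(h)f_1\cdots g_j(h)f_j$$
*converge in $L^2(Z)$ along every Følner sequence, and the limit does not depend on the sequence.*

Almost every orbit can be inserted as a weight, with one null set for all the data.

**Theorem 3.2.** *Let $(Y,\nu)$ be a system and $\phi$ a bounded function on $Y$. Then there is a conull set $Y'\subset Y$ with the following property. For every $y\in Y'$ and all data as in Theorem 3.1, the averages*
$$\mathbb E_\alpha\,\phi(hy)\,g_1(h)f_1\cdots g_j(h)f_j$$
*converge in $L^2(Z)$.*

For $\mathcal G=\mathbb Z$, results of this type are due to Host and Kra [HK09] and Chu [Chu09] for one transformation, and to Frantzikinakis and Host [FH18] for commuting transformations. They rely on nilsequences. The corresponding decomposition of nilpotent correlation sequences over $\mathbb Z$ was obtained recently by Andreevski and Hernández [AH26]. Our argument needs no description of the correlations.

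### 3.1 Polynomial correlations

Let $W_{d,j}\subset\mathbb D^{\mathcal G}$ be the set of all functions
$$\omega(h)=\int_Z f_0\cdot g_1(h)f_1\cdots g_j(h)f_j,$$
where the filtration has length at most $d$ and $\|f_i\|_\infty\le1$ for all $i$.

**Lemma 3.3.** *The set $W_{d,j}$ is compact. It is invariant under left and right translations and under complex conjugation. The product of an element of $W_{d,j}$ and an element of $W_{d',j'}$ lies in $W_{\max(d,d'),\,j+j'}$.*

*Proof.* Translates of polynomial maps are polynomial, which gives translation invariance. For conjugation, conjugate the functions $f_i$. For products, let the product group, with the product filtration, act on the product of the probability spaces.

It remains to show that $W_{d,j}$ is closed. Suppose that $\omega_n\to\omega$ pointwise, and fix a nonprincipal ultrafilter. The ultraproduct of the filtrations that define the $\omega_n$ is a filtration of length at most $d$. It acts by measure-preserving transformations on the Loeb ultraproduct of the probability spaces.

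Derivatives are computed coordinatewise, so the ultraproducts of the polynomial maps are polynomial. Together with the standard parts of the ultraproducts of the functions, these data have correlation $\omega$. ∎

Multiplying correlations on a product system, as in this lemma, is also the device used in [Fra15] and [AH26].

### 3.2 Convergence of weighted multiple averages

*Proof of Theorem 3.2.* Fix $d$, $j$ and $\epsilon>0$. Regard $W=W_{d,j}$ as a subspace of the space (2.2).

Let $Y_{d,j,\epsilon}$ be the set of $y\in Y$ for which there is a finite complex measure $\sigma$ on $W$ such that
$$\limsup_\alpha\ \sup_{\omega\in W}\Big|\mathbb E_\alpha\,\omega(h)\Big(\phi(hy)-\int\overline{\omega'(h)}\,d\sigma(\omega')\Big)\Big|\le\epsilon. \tag{3.4}$$
The supremum can be taken over a countable dense subset of $W$. Hence (3.4) is a Borel condition on $(y,\sigma)$, and $Y_{d,j,\epsilon}$ is analytic.

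We claim that this set is conull. By Lemma 1.4 we may assume that $\nu$ is ergodic. Apply Theorem 2.7 with $X=W$ and $g=\phi$, taking for $K$ the set of all invariant probability measures on $W$. Put $\sigma=\sum_ic_i\lambda^i_y$.

By Lemma 2.5, for a.e. $y$ the inner bracket in (3.4) equals $u(hy)$. The points $x_n$ in (2.8) are now unrestricted, so (3.4) follows. This proves the claim.

Let $Y'$ be the intersection of the sets $Y_{d,j,1/n}$ over all $d$, $j$ and $n$. Fix $y\in Y'$ and data as in Theorem 3.1, normalized so that $\|f_i\|_\infty\le1$. Write
$$F(h)=g_1(h)f_1\cdots g_j(h)f_j.$$
Choose $\sigma$ as in (3.4) for the relevant $d$ and $j$ and for $\epsilon=1/n$. Put $v(h)=\int\overline{\omega'(h)}\,d\sigma(\omega')$.

Whenever $\|f_0\|_\infty\le1$, the function $h\mapsto\int f_0F(h)$ lies in $W$. Hence (3.4) and duality give
$$\limsup_\alpha\big\|\mathbb E_\alpha(\phi(hy)-v(h))F(h)\big\|_{L^1(Z)}\le\epsilon. \tag{3.5}$$

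Now let $\omega'\in W$ be a correlation on a probability space $Z'$. Apply Theorem 3.1 to the product action on $Z'\times Z$, and integrate out $Z'$. This shows that $\mathbb E_\alpha\overline{\omega'(h)}F(h)$ converges in $L^2(Z)$. Integrating against $\sigma$ and using dominated convergence, we find that $\mathbb E_\alpha v(h)F(h)$ converges too.

Since $\epsilon$ is arbitrarily small, (3.5) shows that the averages $\mathbb E_\alpha\phi(hy)F(h)$ are Cauchy in $L^1(Z)$. They are uniformly bounded, so they converge in $L^2(Z)$. ∎

## 4. Return times theorems

The group $\mathcal G$ is again locally compact. We call a space $W$ *convergent* if every point of every finite power of $W$ is generic. The one-point space is convergent.

For countable $\mathcal G$ the space $\prod_{d,j}W_{d,j}$ is convergent as well. To see this, consider a monomial in the coordinate functions and their conjugates on a finite power of this space. Along any orbit it is a polynomial correlation, by Lemma 3.3. Its averages therefore converge by Theorem 3.1, and such monomials span a dense space of continuous functions.

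We say that a statement holds for *universally almost every* $(x_0,\dots,x_k)$ if the quantifiers are ordered as follows. For every system $X_0$ and bounded $f_0$, for a.e. $x_0\in X_0$, for every system $X_1$ and bounded $f_1$, for a.e. $x_1\in X_1$, and so on up to $x_k$. The systems need not be ergodic.

**Theorem 4.1.** *Let $W$ be a convergent space and $k\ge0$. If $k\ge2$, assume that $\mathcal G$ is abelian. Then, for universally almost every $(x_0,\dots,x_k)$, the averages*
$$\mathbb E_\alpha\,F(hw)\prod_{i=0}^kf_i(hx_i)$$
*converge for all $w\in W$ and all $F\in C(W)$.*

For countable $\mathcal G$ the extra weight $F(hw)$ can thus be any polynomial correlation. Over $\mathbb Z$, every nilsequence is a uniform limit of linear combinations of such correlations [Fra15]. So Theorem 4.1 contains the convergence assertion of the final theorem of [ZK13].

**Corollary 4.2.** *For an arbitrary Følner net the following statements are equivalent.*

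1. *The pointwise ergodic theorem holds for bounded functions.*
2. *The return times theorem holds for bounded functions. That is, $\mathbb E_\alpha f_0(hx_0)f_1(hx_1)$ converges for universally almost every $(x_0,x_1)$.*

*If $\mathcal G$ is abelian, then both are equivalent to the multiple term return times theorem for every number of terms.*

*Proof.* Theorem 4.1 with a one-point space $W$ gives the implications from (1). For the converses, take all but one of the functions to be constant. ∎

### 4.1 The universal sets

By the Stone–Weierstrass theorem, every point of $W^{\mathbb N}$ is generic. Replacing $W$ by $W^{\mathbb N}$, we may assume that $W\times W\cong W$.

For every space $X$ define
$$R_0(X)=\{x\in X:\ (x,w)\text{ is generic for every }w\in W\},$$
$$R_{k+1}(X)=\{x\in R_0(X):\ (x,\xi)\in R_k(X\times X)\text{ for }\mathrm m_x\text{-a.e. }\xi\}.$$
Points of $R_0(X)$ are generic, so $\mathrm m_x$ is defined. These sets are preserved by isomorphisms of spaces, and $R_{k+1}(X)\subset R_k(X)$ by induction on $k$.

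**Lemma 4.3.** *The set $R_k(X)$ is coanalytic, and it is conull for every invariant measure on $X$.*

*Proof.* The complement of $R_0(X)$ is the projection of a Borel set. The Kondô–Tugué theorem then shows inductively that every $R_k(X)$ is coanalytic.

Let $\mu$ be an invariant measure on $X$. Every point of $W\times W$ is generic. Hence statement (2) of Theorem 2.1 holds for the space $W$, the full set $W$, and any $F\in C(W)$. Apply statement (1) to the system $(X,\mu)$, letting both functions run through countable dense sets of continuous functions. Tensor products span a dense subspace of $C(X\times W)$, so $\mu(R_0(X))=1$.

Suppose that the conclusion is known for $k$ and all spaces. By Lemma 1.4 it suffices to treat ergodic $\mu$. In that case $\mathrm m_x=\mu$ almost everywhere. The set $R_k(X\times X)$ is conull for $\mu\otimes\mu$, so $\mu(R_{k+1}(X))=1$ by Lemma 1.4. ∎

The definition of $R_{k+1}(X)$ refers to no space other than $X$ and $W$. Nevertheless, it describes exactly the points that can be paired with an arbitrary system.

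**Proposition 4.4.** *Suppose that $k=0$ or that $\mathcal G$ is abelian. Then $x\in R_{k+1}(X)$ if and only if, for every system $(Y,\nu)$,*
$$(x,y)\in R_k(X\times Y)\qquad\text{for }\nu\text{-a.e. }y.$$

*Proof.* Assume the displayed condition. Taking $Y$ to be a point gives $x\in R_k(X)\subset R_0(X)$. Taking $(Y,\nu)=(X,\mathrm m_x)$ then gives $x\in R_{k+1}(X)$.

We prove the converse by induction on $k$, for all spaces at once.

**The case $k=0$.** Let $x\in R_1(X)$. We apply Theorem 2.1 to the space $X\times W$, the closed set $\{x\}\times W$, and any $F\in C(X\times W)$.

Every $\kappa\in V(x,w)$ has first marginal $\mathrm m_x$. It therefore gives full measure to
$$\{(\xi,w'):\ (x,\xi)\in R_0(X\times X)\}.$$
For $(\xi,w')$ in this set and every $w\in W$, the point $(x,w,\xi,w')$ is generic, because $W\times W\cong W$. This verifies statement (2).

Now use statement (1) for countable dense sets of functions in $C(X\times W)$ and $C(Y)$. For a.e. $y$ we find that $(x,w,y)$ is generic for all $w\in W$. This means that $(x,y)\in R_0(X\times Y)$.

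**The inductive step.** Let $k\ge1$ and $x\in R_{k+1}(X)$. By the case $k=0$, we have $(x,y)\in R_0(X\times Y)$ for a.e. $y$. So we can define a measure on $Y\times X\times Y$ by
$$\Theta=\int\delta_y\otimes\mathrm m_{(x,y)}\,d\nu(y)=\lim_\alpha\int\mathbb E_\alpha\,\delta_{(y,hx,hy)}\,d\nu(y). \tag{4.5}$$
Its marginal on $X$ is $\mathrm m_x$.

Since $\mathcal G$ is abelian and $\nu$ is invariant, each measure under the limit in (4.5) is invariant under
$$(y,\xi,\eta)\mapsto(ay,\xi,a\eta),\qquad a\in\mathcal G.$$
Hence so is $\Theta$.

Disintegrate $\Theta$ over $\xi$ into measures $\rho_\xi$ on $Y\times Y$. By uniqueness of the disintegration, for $\mathrm m_x$-a.e. $\xi$ the measure $\rho_\xi$ is invariant under a countable dense subset of $\mathcal G$. By continuity it is invariant under $\mathcal G$.

For $\mathrm m_x$-a.e. $\xi$ we also have $(x,\xi)\in R_k(X\times X)$. Apply the induction hypothesis to this point and to the system $(Y\times Y,\rho_\xi)$. It gives
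$$(x,\xi,y,\eta)\in R_{k-1}(X\times X\times Y\times Y)\qquad\text{for }\rho_\xi\text{-a.e. }(y,\eta).$$
By Lemmas 4.3 and 1.4 this holds $\Theta$-almost everywhere.

Finally, use Lemma 1.4 with the disintegration over $y$ in (4.5), and permute the coordinates. For a.e. $y$ we obtain
$$\big((x,y),(\xi,\eta)\big)\in R_{k-1}\big((X\times Y)^2\big)\qquad\text{for }\mathrm m_{(x,y)}\text{-a.e. }(\xi,\eta).$$
This says that $(x,y)\in R_k(X\times Y)$. ∎

### 4.2 Wiener–Wintner return times theorem

*Proof of Theorem 4.1.* By Lemma 4.3, almost every $x_0$ lies in $R_k(X_0)$. Given such a point and a system $X_1$, Proposition 4.4 gives
$$(x_0,x_1)\in R_{k-1}(X_0\times X_1)\qquad\text{for a.e. }x_1.$$
Continuing in this way we reach
$$(x_0,\dots,x_k)\in R_0(X_0\times\dots\times X_k).$$
This proves convergence for all $w$ and $F$ when the functions $f_i$ are continuous. If $k\le1$, only the case $k=0$ of the proposition has been used.

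For bounded $f_i$, normalize $\|f_i\|_\infty\le1$ and take continuous approximants $f_{i,n}$ from Lemma 1.3. At the $i$-th step require in addition that $x_i$ satisfy the conclusion of that lemma. This condition involves only $X_i$ and $f_i$.

Replacing each $f_i$ by $f_{i,n}$ changes the average by at most
$$\|F\|_\infty\sum_{i=0}^k\mathbb E_\alpha|f_i-f_{i,n}|(hx_i).$$
The limit of this bound in $\alpha$ tends to zero as $n\to\infty$. Hence the original averages converge. ∎

The Dunford–Zygmund theorem now yields a multiparameter form of the theorems of Bourgain and Rudolph.

**Corollary 4.6.** *Let $d,k\ge1$. For actions $T_0,\dots,T_k$ of $\mathbb Z^d$ and universally almost every $(x_0,\dots,x_k)$, the averages*
$$\frac1{N_1\cdots N_d}\sum_{n\in[1,N_1]\times\dots\times[1,N_d]}\omega(n)\prod_{i=0}^kf_i(T_i^nx_i)$$
*converge as $\min(N_1,\dots,N_d)\to\infty$, simultaneously for all polynomial correlations $\omega$ on $\mathbb Z^d$. This includes the constant function and all characters.*
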